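\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{prop}[Th]{Proposition}
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{corol}[Th]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\bw}{\mathbf w}
\newcommand{\bs}{\mathbf s}
\newcommand{\Bun}{\mathrm{Bun}_G}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\Lisse}{\mathrm{Lisse}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
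\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\iHom}{\mathcal{H}om}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\all}{\mathrm{all}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{\bf MOTIVES ON THE STACK OF $G$-BUNDLES AND LANGLANDS' RECIPROCITY}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Weil singled out a class of Hecke characters, those of type $A_0$, which are related to the cohomology of algebraic varieties. Langlands and Clozel turned this observation into a principle: an automorphic form is \emph{algebraic} precisely when its parameter comes from a \emph{motive}. In this paper we prove a sheaf-theoretic form of that principle.

Let $X$ be a compact complex curve and $G$ a semisimple group. In \cite[1.5]{Gi} Ginzburg used the geometric Satake equivalence to attach a flat $G^\vee$-bundle to a Hecke eigensheaf of geometric origin on $\Bun$. He then made a two-part conjecture in the reverse direction. First, each flat bundle with a finite automorphism group should give a packet of perverse sheaves with nilpotent characteristic variety. Second, if the flat bundle is a variation of mixed Hodge structure, these sheaves should be mixed Hodge modules. The flat bundle is allowed to be reducible, and this is the case in which the word `mixed' matters.

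Thirty years later Gaitsgory, Raskin and their collaborators \cite{GLC} established the geometric Langlands equivalence
\begin{equation}
\Sh_{\Nilp}(\Bun)\simeq\IndCoh_{\Nilp}(\LS),\tag{0.1}
\end{equation}
where $\LS$ is the stack of $G^\vee$-local systems on $X$. Both sides of (0.1) are topological, and neither records Hodge structures or motives. Our aim is to lift (0.1) to a setting that does. We treat the two sides in turn.

On the left, we replace sheaves by mixed Hodge modules, or by Nori motives. On the right we use an idea of Drinfeld. A quasi-coherent sheaf $\F$ on $\LS$ is equivalent to the family of local systems on the powers of $X$
\begin{equation}
H_I(V)=\Gamma(\LS,\E_V\otimes\F),\qquad V\in\Rep\big((G^\vee)^I\big),\tag{0.2}
\end{equation}
where $\E_V$ is the tautological bundle on $\LS\times X^I$. A \emph{motivic} sheaf on $\LS$ is defined by asking all the $H_I(V)$ to be motives. The main results now read as follows.

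\smallskip
{\em An irreducible automorphic sheaf is of Hodge, resp.\ geometric, origin if and only if its Langlands parameter is. The equivalence (0.1) lifts to an equivalence between mixed Hodge modules, resp.\ Nori motives, on $\Bun$ and the corresponding motivic sheaves on $\LS$. Both parts of Ginzburg's conjecture hold, with the Hecke property understood for the sum of the packet.}
\smallskip

The method is to study the right adjoint $F\mapsto F^\sharp$ of the realization functor. For an arbitrary sheaf $F$, the motive $F^\sharp$ has no reason to be constructible along any stratification. The key point is that $\sharp$ commutes with Hecke operators. If $F$ is automorphic with a motivic parameter, this forces the characteristic variety of $F^\sharp$ into the global nilpotent cone. That cone is Lagrangian, so $F$ can be recovered from $F^\sharp$ by checking one point at a time.

Let us place this among earlier work. The equivalence (0.1) is an input here, and we do not reprove it. We also rely on \cite{AGKRRV,FR,NY}. For irreducible parameters the first part of the conjecture is contained in \cite{GLC,FR}. For $GL_n$ and irreducible parameters, the construction of \cite{FGV} is by standard sheaf operations, so it also works for Hodge modules. Hecke operators were used in \cite{Yun,Fae} to show that certain rigid local systems are motivic; this is the easier half of our first theorem. Hodge and motivic forms of the Satake equivalence are in \cite{Fe,RS}, and a motivic form of the local theory is developed in \cite{Sch}. Mixed Hodge structures on the local rings of $\LS$ go back to \cite{Ha,ES}. The description of sheaves of geometric origin as modules over an algebra in motives is due to Drew, Ayoub and Tubach, see \cite{Ay,Tu}. Our results are limited to the unramified case over $\C$, and to Nori's motives rather than Voevodsky's.

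Chapter 1 contains the definitions and statements. Chapter 2 develops the functor $\sharp$. The three theorems are proved in chapters 3, 4 and 5; the first of them does not use (0.1). The results that we quote are stated in the two appendices, as (G1)--(G7) and (M1)--(M3).

\bigskip
\centerline{\bf Table of Contents}
\medskip
{\footnotesize\sc\noindent
1. Main results\\
2. The right adjoint of realization\\
3. Hecke operators and algebraicity\\
4. The motivic equivalence\\
5. Eigensheaves\\
6. Appendix A: Automorphic sheaves\\
7. Appendix B: Hodge modules and Nori motives\par}

\section{Main results}

\subsection{Sheaves and motives}
For a complex variety $S$, let $\Sh(S)$ be the ind-completion of the bounded derived category of constructible sheaves of $\C$-vector spaces. Let $\Mot(S)$ be the ind-completion of the bounded derived category of either
\begin{itemize}
\item[(H)] Saito's mixed Hodge modules, or
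\item[(N)] perverse Nori motives.
\end{itemize}
In both cases we extend scalars to $\C$ and adjoin a square root of the Tate twist. We treat the two cases together and call objects of $\Mot$ \emph{motives}. For a stack, $\Sh$ and $\Mot$ are defined as limits over smooth affine charts. Derived categories are understood as $\infty$-categories and carry the perverse $t$-structure. We write $r:\Mot\to\Sh$ for the realization.

A bounded motive is \emph{lisse} if its realization is a union of local systems of finite rank. In case (H), lisse motives of finite rank on a smooth projective variety are graded-polarizable variations of mixed Hodge structure.

Let $\Sh^{\alg}(S)\subset\Sh(S)$ be the subcategory generated under colimits by the image of $r$. Its objects are called \emph{algebraic}. On a stack the condition is imposed on each chart. An irreducible perverse sheaf is algebraic in case (H) if it is a direct summand of a polarizable pure Hodge module. It is algebraic in case (N) if it is of geometric origin.

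\subsection{Langlands parameters}
Fix a connected semisimple group $G$, a smooth projective connected curve $X$ of genus $g>1$, and a point $x\in X$. Put
\[\LS=\Hom(\pi_1(X,x),G^\vee)/G^\vee.\]
For a finite set $I$ and $V\in\Rep((G^\vee)^I)$, there is a Hecke functor
\[T_V:\Sh(\Bun)\to\Sh(\Bun\times X^I),\]
normalized so that $T_\C F=F\boxtimes\C$. A point $\sigma\in\LS$ gives a local system $V_\sigma$ on $X^I$.

Let $\A\subset\Sh(\Bun)$ be the category of \emph{automorphic sheaves}, that is, of objects whose characteristic variety lies in the global nilpotent cone. By (G2) it splits as
\[\A=\bigoplus_\sigma\A_\sigma,\]
where $\sigma$ runs over the semisimple $G^\vee$-local systems. An irreducible automorphic sheaf lies in a single summand $\A_\sigma$, and $\sigma$ is called its \emph{parameter}. We call $\sigma$ \emph{algebraic} if $V_\sigma$ is algebraic for all $V\in\Rep(G^\vee)$.

\subsection{Reciprocity}
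\begin{Th}\label{A}
If $\sigma$ is algebraic, then every object of $\A_\sigma$ is algebraic. If $\sigma$ is not algebraic, then no non-zero object of $\A_\sigma$ is algebraic.
\end{Th}

\begin{corol}
An irreducible automorphic sheaf is of geometric origin if and only if its parameter is. It is a summand of a pure Hodge module (on each chart) if and only if each $V_\sigma$ is a summand of a polarizable rational variation of Hodge structure.
\end{corol}

The sheaf is not assumed to be cuspidal, tempered, or an eigensheaf. We write $\A^{\alg}$ for the sum of the $\A_\sigma$ over all algebraic $\sigma$.

\subsection{Equivalence of categories}
A \emph{system} $H$ consists of the following data:
\begin{itemize}
\item for each finite set $I$, a $\C$-linear functor $H_I$ from $\Rep((G^\vee)^I)$ to local systems on $X^I$, possibly of infinite rank;
\item for each map $\zeta:I\to J$, an isomorphism $\Delta_\zeta^*H_I(V)\simeq H_J(V^\zeta)$, functorial in $V$ and compatible with composition.
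\end{itemize}
Here $\Delta_\zeta:X^J\to X^I$ is the map induced by $\zeta$, and $V^\zeta$ is the restriction of $V$ to $(G^\vee)^J$. By (G6), formula (0.2) identifies systems with quasi-coherent sheaves on $\LS$.

A \emph{motivic system} is defined in the same way, with lisse motives in place of local systems. Motivic systems form an abelian category $\bS$. It has an exact faithful functor $r$ to quasi-coherent sheaves on $\LS$. We introduce two categories:
\begin{itemize}
\item $\Coh^{\rm mot}_{\Nilp}(\LS)\subset D^b(\bS)$ consists of the complexes whose realization is coherent, with nilpotent singular support in the sense of \cite{AG};
\item $\Mot^c_{\Nilp}(\Bun)\subset\Mot(\Bun)$ consists of the bounded motives whose realization is a compact object of $\A$.
\end{itemize}

\begin{Th}\label{B}
There is an equivalence
\[\Mot^c_{\Nilp}(\Bun)\simeq\Coh^{\rm mot}_{\Nilp}(\LS)\]
which the realization functors intertwine with the geometric Langlands equivalence.
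\end{Th}

\subsection{Ginzburg's conjecture}
Let $\sigma$ be a $G^\vee$-local system whose automorphism group $S_\sigma$ is finite. It need not be semisimple. For example, if $G^\vee=PGL_2$, any non-split extension of two distinct local systems of rank one will do.

A \emph{motivic structure} on $\sigma$ is a tensor functor $V\mapsto\bV$ from $\Rep(G^\vee)$ to lisse motives on $X$ which lifts $V\mapsto V_\sigma$. In case (H) this is a variation of mixed Hodge structure on the flat bundle $\sigma$. Taking external products, we get a motivic system $\bH_\sigma$ with $\bH_{\sigma,I}(V)=\bV$.

\begin{Th}\label{C}
\begin{enumerate}
\item[(i)] There is a canonical constructible perverse sheaf $A\in\A$ with an action of $S_\sigma$ and with equivariant Hecke isomorphisms
\[T_VA\simeq A\boxtimes V_\sigma.\]
For each irreducible representation $\chi$ of $S_\sigma$, the sheaf $A_\chi=(A\otimes\chi)^{S_\sigma}$ is non-zero, and $A\simeq\bigoplus_\chi A_\chi^{\oplus\dim\chi}$.
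\item[(ii)] A motivic structure on $\sigma$ determines a perverse motive $M$ on $\Bun$ with $rM=A$, such that the Hecke isomorphisms lift to isomorphisms of motives
\[T_VM\simeq M\boxtimes\bV.\]
\item[(iii)] If $\sigma$ carries a variation of mixed Hodge structure, then every $A_\chi$ is a mixed Hodge module.
\end{enumerate}
\end{Th}

\noindent{\bf Remark.} The packet of \cite{Gi} attached to $(\sigma,\chi)$ is formed by the $\dim\chi$ summands $A_\chi$ of $A$. The eigenvalue equation holds for the sum $A$. For an individual summand it becomes
\[T_VA_\chi\simeq\bigoplus_{\chi'}A_{\chi'}\boxtimes\Hom_{S_\sigma}(\chi',\chi\otimes V_\sigma).\]
The conjecture has to be read in this way, since Hecke operators permute the connected components of $\Bun$.

\section{The right adjoint of realization}

\subsection{}
Let $\GG$ be the Tannaka group of motives over a point, see (M2). Let $\Lambda$ be its regular representation. This is a commutative algebra in $\Mot(\mathrm{pt})$ with $r\Lambda=\OO(\GG)$.

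On a variety, the functor $r$ is $t$-exact and preserves colimits and compact objects. Hence it has a right adjoint $F\mapsto F^\sharp$, which is left $t$-exact and preserves colimits. We put
\[\Phi F=r(F^\sharp).\]
Since $\sharp$ is lax monoidal, $F^\sharp$ is a $\Lambda$-module and $\Phi F$ is an $\OO(\GG)$-module. We view $\C$ as an $\OO(\GG)$-module by evaluation at the identity.

\begin{lemma}\label{sharp}
\begin{enumerate}
\item[(i)] The functors $\sharp$ and $\Phi$ commute with $f^!$ and $f_*$, and with $\iHom(K,-)$ for any compact motive $K$.
\item[(ii)] $(rM)^\sharp=M\otimes\Lambda$.
\item[(iii)] The functor $N\mapsto rN\otimes_{\OO(\GG)}\C$ is a monoidal equivalence from $\Lambda$-modules in $\Mot(S)$ onto $\Sh^{\alg}(S)$, with inverse $\sharp$. The natural map
\[\rho_F:\Phi F\otimes_{\OO(\GG)}\C\to F\]
is an isomorphism if and only if $F$ is algebraic. Over a point this holds for all $F$.
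\item[(iv)] The perverse cohomology of an algebraic complex is algebraic, and so are all its irreducible constituents. The functor $\sharp$ is $t$-exact on bounded below algebraic complexes.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $r$ commutes with $f_!$, $f^*$ and $K\otimes-$. Passing to right adjoints gives (i) for $\sharp$. Since $r$ commutes with all six operations, (i) follows for $\Phi$.

The object $\Lambda$ is injective and represents the dual of the fiber functor. So $\RHom(1,K\otimes\Lambda)=rK$ for $K\in\Mot(\mathrm{pt})$. Let $M,N$ be compact motives on $S$, and let $a:S\to\mathrm{pt}$ be the projection. Then
\[\RHom(N,M\otimes\Lambda)=\RHom(1,a_*\iHom(N,M)\otimes\Lambda)=\RHom(rN,rM).\]
This proves (ii).

The functor in (iii) is left adjoint to $\sharp$, and $\rho$ is the counit. Both functors preserve colimits. By (ii), the unit is an isomorphism on the generators $M\otimes\Lambda$. Hence the functor is fully faithful, and (iii) follows.

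For (iv), consider the ind-perverse sheaves all of whose constituents occur in realizations of perverse motives. They form a Serre subcategory closed under direct sums. It therefore contains the perverse cohomology of every algebraic complex. By (M3), an irreducible object $P$ of this subcategory is a direct summand of $rM$ for some perverse motive $M$. So $P$ is algebraic, and $P^\sharp$ is perverse because it is a summand of $M\otimes\Lambda$. Both properties pass to extensions and filtered colimits. Together with the left $t$-exactness of $\sharp$, this gives (iv).
\end{proof}

By (i), $\sharp$ commutes with smooth pull-back. It is thus computed chart by chart on a stack. The lemma then holds for stacks and for schematic morphisms of finite type, with $K$ compact on each chart. We note one special case of (i). If $\mathbf E$ is a lisse motive of finite rank on a smooth variety, then $\mathbf E\otimes-=\iHom(\mathbf E^\vee,-)$. Hence, for every $F$,
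\begin{equation}
(F\boxtimes r\mathbf E)^\sharp=F^\sharp\boxtimes\mathbf E.\tag{2.1.2}
\end{equation}

\subsection{}
\begin{lemma}\label{lisse}
Let $E$ be an algebraic local system on a smooth connected variety. Then $E^\sharp$ is lisse. If $E$ is irreducible, it is a direct summand of $r\mathbf E$ for some lisse motive $\mathbf E$ of finite rank.
\end{lemma}

\begin{proof}
We may assume that $E$ is irreducible. Its dual is also algebraic. By lemma \ref{sharp}(iii), $E^\sharp$ is a dualizable $\Lambda$-module. Hence $\Phi E$ defines a dualizable complex of sheaves of $\OO(\GG)$-modules in the analytic topology. Such a complex is locally constant.

By (M3), $E$ is a summand of a semisimple object $rM$. So $\Phi E$ is a summand of $rM\otimes\OO(\GG)$, and is therefore, up to shift, a direct sum of irreducible perverse sheaves. Each of them is locally constant. Thus $E^\sharp$ is lisse.

The counit $\Phi E\to E$ is non-zero. It is therefore surjective on $r\mathbf E$ for some submotive $\mathbf E\subset E^\sharp$ of finite rank. This surjection splits, because $r\mathbf E$ is semisimple.
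\end{proof}

\section{Hecke operators and algebraicity}

\subsection{}\label{hecke}
We first lift the Hecke functors to motives, cf.\ \cite{Fe,RS}. For irreducible $V\in\Rep((G^\vee)^I)$, the kernel of $T_V$ is the intersection complex $K_V$ of a Schubert substack of the Hecke stack over $X^I$. The projections $h_1$ and $h_2$ of this substack to $\Bun$ and to $\Bun\times X^I$ are schematic and proper. Up to shift,
\[T_VF=h_{2*}\,\iHom(\mathbb DK_V,h_1^!F).\]
We lift $K_V$ to the intersection motive, twisted by half the relative dimension. The same formula then defines $T_V$ on motives. We normalize the shift and twist so that $T_\C M=M\boxtimes1$.

The isomorphisms that express composition and fusion of Hecke functors also lift. Indeed, they are built from base change and from the decomposition of convolutions $K_V*K_{V'}$ into kernels $K_W$. Convolution is semismall, so each multiplicity space has a basis of fundamental classes of irreducible components of a fiber. With our twists it is therefore a trivial motive.

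In particular, $T_V$ preserves algebraic sheaves. Moreover, lemma \ref{sharp}(i) gives, for \emph{every} $F\in\Sh(\Bun)$,
\begin{equation}
T_V(F^\sharp)=(T_VF)^\sharp,\qquad T_V\Phi F=\Phi T_VF.\tag{3.1.1}
\end{equation}

\subsection{}
Next we determine which local systems on $X$ occur in $T_VF$. Let $\Lisse(X)\subset\Sh(X)$ be the subcategory generated by local systems of finite rank. It is the derived category of locally finite representations of $\pi_1(X,x)$.

Let $E$ be an irreducible local system. Choose a primitive idempotent belonging to $E$ in the pro-finite-dimensional completion of $\C[\pi_1(X,x)]$. Its image is an exact functor $\varepsilon_E$ from $\Lisse(X)$ to vector spaces. This functor is a direct summand of the fiber at $x$, and its dimension is the Jordan--H\"older multiplicity of $E$.

\begin{lemma}\label{occur}
Let $F\in\A_\sigma$ be non-zero and let $V\in\Rep(G^\vee)$.
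\begin{enumerate}
\item[(i)] $(\id\otimes\varepsilon_E)T_VF\ne0$ if and only if $E$ is a constituent of $V_\sigma$.
\item[(ii)] $T_VF$ lies in the subcategory generated under colimits by the objects $B\boxtimes E$, where $B\in\A$ and $E$ is a constituent of $V_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\LS_\sigma$ be the formal stack of (G2), and put $\mathcal V=(\id\otimes\varepsilon_E)\E_V$. This is a direct summand of the vector bundle $\E_{V,x}$ on $\LS_\sigma$. So it is a vector bundle, and its rank is the multiplicity of $E$ in $V_\sigma$. By (G2),
\[(\id\otimes\varepsilon_E)T_VF=\mathcal V\otimes F.\]
If the rank is zero, this object vanishes. If the rank is positive, $F$ is a retract of $\mathcal V^\vee\otimes\mathcal V\otimes F$, so the object does not vanish. This proves (i).

Let $\mathcal L\subset\Lisse(X)$ be generated by the constituents of $V_\sigma$. It is the common kernel of the remaining functors $\varepsilon_E$. By (i), for each compact $B\in\A$, the complex $(\RHom(B,-)\otimes\id)T_VF$ lies in $\mathcal L$. Since $\A$ is compactly generated, $T_VF\in\A\otimes\mathcal L$.
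\end{proof}

\subsection{Proof of theorem \ref{A}}
For a complex point $y$ of $\Bun$, write $i_y^!$ for the costalk at $y$.

\begin{lemma}\label{points}
If $F\in\A$ and $i_y^!F=0$ for all $y$, then $F=0$.
\end{lemma}

\begin{proof}
The global nilpotent cone is Lagrangian \cite[6.5]{Gi}. So each chart has a finite stratification along which all objects of $\A$ are ind-lisse. An ind-lisse complex with zero costalks vanishes. Now use descending induction on the dimension of the strata.
\end{proof}

\begin{prop}\label{key}
If $\sigma$ is algebraic and $F\in\A_\sigma$, then $\Phi F\in\A$.
\end{prop}

\begin{proof}
By (G1) it suffices to show that $T_V\Phi F$ lies in $\Sh(\Bun)\otimes\Lisse(X)$. By (3.1.1), this object is $\Phi T_VF$. Since $\Phi$ preserves colimits, lemma \ref{occur}(ii) reduces us to the objects $\Phi(B\boxtimes E)$, with $E$ irreducible and algebraic. By lemma \ref{lisse} and (2.1.2), such an object is a summand of $\Phi B\boxtimes r\mathbf E$, where $r\mathbf E$ is a local system.
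\end{proof}

Let $\sigma$ be algebraic and $F\in\A_\sigma$. By the proposition, the source and the target of $\rho_F$ both lie in $\A$. The functor $i_y^!$ commutes with $\Phi$ and with colimits. So $i_y^!\rho_F$ is the map $\rho$ for the complex $i_y^!F$ on a point, which is an isomorphism. By lemma \ref{points}, $\rho_F$ is an isomorphism. Thus $F$ is algebraic.

Conversely, suppose that $F\in\A_\sigma$ is non-zero and algebraic. Let $E$ be a constituent of some $V_\sigma$. By lemmas \ref{occur}(i) and \ref{points}, there is a point $y$ such that $E$ occurs in the cohomology of $(i_y\times\id)^!T_VF$. This is an algebraic complex on $X$. By lemma \ref{sharp}(iv), $E$ is algebraic. Hence $\sigma$ is algebraic. \qed

\section{The motivic equivalence}

\subsection{The motivic Whittaker functor}
Let $\bA\subset\Mot(\Bun)$ consist of the motives whose realization lies in $\A$. By theorem \ref{A} and proposition \ref{key}, we have adjoint functors
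\[r:\bA\rightleftarrows\A^{\alg}:\sharp.\]
Let $w=\Psi\circ\LL:\A\to\QCoh(\LS)$ be the $t$-exact functor of (G5). By (G4), for perverse $F$ the system attached to $wF$ is
\begin{equation}
V\mapsto(c\boxtimes\id)T_VF,\tag{4.1.1}
\end{equation}
where $c$ is the Whittaker functional.

Let $\cS$ be the category of quasi-coherent sheaves on $\LS$ supported over algebraic parameters. These sheaves correspond exactly to the systems whose terms are unions of algebraic local systems. To see this, use (G6) and apply the proof of lemma \ref{occur}(i) to a sheaf $\F\ne0$ supported over $\sigma$. It shows that the constituents of $H_I(V)$ are among those of $V_\sigma$. It also shows that each constituent of $V_\sigma$, $V\in\Rep(G^\vee)$, occurs in the restriction of some $H_{\{1,2\}}(V\boxtimes V')$ to $X\times\{x\}$. Indeed, the non-zero sheaf $\mathcal V\otimes\F$ acquires a section after tensoring with some $\E_{V',x}$.

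It follows that $r$ maps $\bS$ to $\cS$. By lemmas \ref{sharp} and \ref{lisse}, applying $\sharp$ term by term gives an exact right adjoint $\sharp:\cS\to\bS$.

The functor $c\boxtimes\id$ is a composition of the operations listed in lemma \ref{sharp}(i). So formula (4.1.1) makes sense for a perverse $M\in\bA$. The resulting motives are lisse, as one sees on realizations. They have fusion isomorphisms by \S\ref{hecke}. The required identities hold because $r$ is faithful on perverse motives. We obtain an exact functor
\[\bw:\bA^\heartsuit\to\bS,\qquad r\circ\bw=w\circ r,\qquad\bw\circ\sharp=\sharp\circ w.\]

\subsection{The tempered quotient}
Let $\mathcal K\subset\A^{\alg}$ be the kernel of $w$, and let $\mathbf K\subset\bA$ be its preimage under $r$. Both subcategories are stable under colimits and truncations. We call an object \emph{closed} if it is right orthogonal to $\mathcal K$, resp.\ to $\mathbf K$. By adjunction, $F^\sharp$ is closed whenever $F$ is.

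By (G4) and (G7), $w$ identifies $\A^{\alg}/\mathcal K$ with the category of complexes on $\LS$ whose cohomology lies in $\cS$. Let $s$ be the right adjoint of this quotient functor. It is left $t$-exact, and it is an equivalence onto the closed objects.

Similarly, the quotient $\bQ=\bA/\mathbf K$ inherits a $t$-structure. The quotient functor has a left $t$-exact right adjoint $\bs$, which is an equivalence onto the closed motives. The heart $\bQ^\heartsuit$ is the Serre quotient of $\bA^\heartsuit$ by the kernel of $\bw$. Thus $\bw$ induces an exact faithful functor $\bQ^\heartsuit\to\bS$.

\begin{prop}\label{temp}
This functor is an equivalence, and it extends to an equivalence $\bQ^b\simeq D^b(\bS)$ compatible with realization.
\end{prop}

\begin{proof}
By the Artin--Rees lemma, each object of $\cS$ embeds in an object $J\in\cS$ that is injective among all quasi-coherent sheaves on $\LS$. The unit $\bH\to(r\bH)^\sharp=\bH\otimes\Lambda$ is injective. Hence each $\bH\in\bS$ embeds in some $J^\sharp$.

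Put $\widetilde J=(sJ)^\sharp$. This motive is closed. By lemma \ref{sharp}(iv) and the identity $\bw\circ\sharp=\sharp\circ w$, its image in $\bQ$ lies in the heart, and $\bw\widetilde J=J^\sharp$. For $M\in\bA^\heartsuit$ we have
\[\Hom_{\bQ}(M,\widetilde J[n])=\Hom_\A(rM,sJ[n])=\Hom_{\QCoh(\LS)}(r\bw M,J[n]).\]
By (G7), $\QCoh(\LS)$ is the derived category of its heart. So the last group vanishes for $n\ne0$. For $n=0$ it equals $\Hom_\bS(\bw M,\bw\widetilde J)$.

Thus a map from $\bw M$ to $J^\sharp$ lifts uniquely to $\bQ^\heartsuit$, and the lift of an embedding is an embedding. It follows that each object of $\bQ^\heartsuit$ is the kernel of a map $\widetilde J^0\to\widetilde J^1$. Hence $\bw$ is fully faithful on $\bQ^\heartsuit$. Each object of $\bS$ is the kernel of a map $(J^0)^\sharp\to(J^1)^\sharp$, so $\bw$ is also essentially surjective.

Finally, every class in $\Hom_\bQ(M,M'[n])$ with $n>0$ and $M,M'\in\bQ^\heartsuit$ is killed by an embedding $M'\hookrightarrow\widetilde J$. By \cite[3.1.16]{BBD}, the natural functor $D^b(\bQ^\heartsuit)\to\bQ^b$ is an equivalence. It commutes with $r$, because $r$ is $t$-exact.
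\end{proof}

\subsection{}
We now return from the quotient $\bQ$ to $\bA$. We call $F\in\A^{\alg}$ \emph{stably closed} if $F\otimes W$ and $\Phi F\otimes W$ are closed for every vector space $W$.

\begin{prop}\label{lift}
Let $\bH\in D^b(\bS)$, and suppose that $F=s(r\bH)$ is stably closed. Then the natural map $r(\bs\bH)\to F$ is an isomorphism.
\end{prop}

\begin{proof}
For any $\bH'\in D^b(\bS)$, let $D(\bH')$ be the cone of the map $r\bs\bH'\to sr\bH'$. This map is an isomorphism modulo $\mathcal K$, and its target is closed. So $D(\bH')=0$ as soon as $r\bs\bH'$ is closed.

Let $\overline\Lambda$ be the cokernel of $1\to\Lambda$. Put
\[\bH_n=\bH\otimes\overline\Lambda^{\otimes n},\qquad W_n=(r\overline\Lambda)^{\otimes n}.\]
Since $F\otimes W_n$ is closed, it equals $s(r\bH_n)$. Right adjoints compose, so
\[\bs(\bH_n\otimes\Lambda)=\bs\big((r\bH_n)^\sharp\big)=(F\otimes W_n)^\sharp.\]
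The realization of this motive is $\Phi F\otimes W_n$, which is closed. Hence $D(\bH_n\otimes\Lambda)=0$. The triangles $\bH_n\to\bH_n\otimes\Lambda\to\bH_{n+1}$ now give
\[D(\bH)\simeq D(\bH_n)[-n]\qquad\text{for all }n.\]
The functors $s$ and $\bs$ are left $t$-exact, so the complexes $D(\bH_n)$ are bounded below uniformly in $n$. Therefore $D(\bH)=0$.
\end{proof}

\begin{lemma}\label{compact}
Every compact object $F\in\A^{\alg}$ is stably closed.
\end{lemma}

\begin{proof}
For any compact $F'\in\A$, the complex $\LL F'$ is coherent. Hence $\LL(F'\otimes W)$ is bounded below. By (G7), $F'\otimes W$ is right orthogonal to the kernel of $w$. It remains to show that $\Phi F$ is a retract of a finite colimit of objects of this form.

By (G3), $F$ is compact in $\Sh(\Bun)$. By lemma \ref{sharp}(iii), $F^\sharp$ is a compact $\Lambda$-module in $\Mot(\Bun)$. The category of such modules has compact generators $f_!N\otimes\Lambda$, where $f$ is a smooth affine chart and $N$ is a compact motive. Their realizations are compact $\OO(\GG)$-modules in $\Sh(\Bun)$. So $\Phi F$ is a compact $\OO(\GG)$-module.

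By proposition \ref{key}, $\Phi F$ lies in the full subcategory of $\OO(\GG)$-modules in $\A$, and it is compact there too. That subcategory is generated by the objects $F'\otimes\OO(\GG)$, with $F'\in\A$ compact. The claim follows.
\end{proof}

\subsection{Proof of theorem \ref{B}}
By proposition \ref{temp}, the functor $\bs:D^b(\bS)\to\bA$ is fully faithful. We show that it maps $\Coh^{\rm mot}_{\Nilp}(\LS)$ onto $\Mot^c_{\Nilp}(\Bun)$.

Let $\bH\in\Coh^{\rm mot}_{\Nilp}(\LS)$. Then $F=\LL^{-1}(r\bH)$ is a compact object of $\A^{\alg}$. By lemma \ref{compact} it is stably closed; in particular $F=s(r\bH)$. Proposition \ref{lift} gives $r(\bs\bH)=F$. The motive $\bs\bH$ is bounded below and has bounded realization, so it is bounded. Thus it lies in $\Mot^c_{\Nilp}(\Bun)$, and $\bs$ lifts $\LL^{-1}$.

Conversely, let $M\in\Mot^c_{\Nilp}(\Bun)$, and let $\bH$ be its image in $\bQ^b=D^b(\bS)$. Then $r\bH=\LL(rM)$, so $\bH\in\Coh^{\rm mot}_{\Nilp}(\LS)$. By the previous paragraph, the unit $M\to\bs\bH$ becomes an isomorphism after realization. By (M1), it is an isomorphism. \qed

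\section{Eigensheaves}

In this chapter $\sigma$ has a finite automorphism group. Let $j:U\hookrightarrow\LS$ be the open substack of all such local systems. It is smooth, because the obstruction space $H^2(X,\mathfrak g^\vee_\sigma)$ is dual to $H^0(X,\mathfrak g^\vee_\sigma)=0$.

\subsection{}
We will use the larger category $\A^{\all}$ of (G2). The functor $w=\Psi\circ\LL$ is defined on it as well.

\begin{lemma}\label{local}
Let $F\in\A^{\all}$ satisfy $T_{\mathfrak g^\vee}F\simeq F\boxtimes\mathfrak g^\vee_\sigma$. Then $\LL F=j_*j^*\LL F$. Moreover, $F$ is both left and right orthogonal to the kernel of $w$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_{2g}$ generate $\pi_1(X,x)$, and put $\E=\E_{\mathfrak g^\vee,x}$. Consider the map of vector bundles on $\LS$
\[d=\sum_k(\gamma_k-1):\E^{\oplus2g}\to\E.\]
The adjoint representation is self-dual, so $d$ is surjective exactly over $U$. The hypothesis identifies $d\otimes\id_F$ with $d_\sigma\otimes\id_F$, where $d_\sigma$ is the fiber of $d$ at $\sigma$. Hence $d\otimes\id_F$ has a section.

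Let $z:\mathrm{Spec}\,k\to\LS\setminus U$ be a field-valued point. Choose a non-zero linear form $\ell:z^*\E\to k$ with $\ell\circ d=0$. After tensoring with $F$, the maps $d$ and $\ell$ give
\[\E^{\oplus2g}\otimes z_*k\otimes F\longrightarrow\E\otimes z_*k\otimes F\longrightarrow z_*k\otimes F.\]
Both arrows have sections, and their composition is zero. Hence $z_*k\otimes F=0$.

The sheaves $z_*k$ generate the category of quasi-coherent complexes supported outside $U$. This holds for a Noetherian affine scheme, and therefore for its quotient by a reductive group. It follows that $F=j_*\OO_U\otimes F$, which is the first assertion.

Over the smooth stack $U$, the functors $\Psi$ and $\Xi$ of (G7) are mutually inverse. So $j^*$ kills the kernel of $\Psi$, which gives the right orthogonality. Both functors are $\QCoh(\LS)$-linear, so also $\LL F=\Xi\Psi\LL F$. This gives the left orthogonality.
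\end{proof}

\subsection{Proof of theorem \ref{C}(i)}
Let $i:\mathrm{pt}\to\LS$ be the point $\sigma$. This morphism is affine and factors through $U$. Put
\[A=\LL^{-1}\Xi(i_*\C)\in\A^{\all}.\]
The group $S_\sigma$ acts on $i_*\C$, and every isotypic component is non-zero. The projection formula $\E_V\otimes i_*\C=i_*\C\boxtimes V_\sigma$ gives equivariant Hecke isomorphisms
\[\alpha_V:T_VA\simeq A\boxtimes V_\sigma.\]
In particular, lemma \ref{local} applies to $A$.

We check that $A$ is constructible. By (G2) and (G4), each stalk of $A$ has the form $\RHom(\mathcal M,\LL A)$ for a coherent complex $\mathcal M$. By the lemma, this is the dual of the derived fiber of $j^*\mathcal M$ at $\sigma$. Since $U$ is smooth, that fiber has finite-dimensional total cohomology. The characteristic variety of $A$ lies in an algebraic Lagrangian cone. So $A$ is constructible, and $A\in\A$.

We check that $A$ is perverse. The functor $w$ is $t$-exact on $\A$, and $wA=i_*\C$ lies in degree zero. So $w$ kills $\tau^{<0}A$ and $\tau^{>0}A$. By the lemma, the maps $\tau^{<0}A\to A$ and $A\to\tau^{>0}A$ are zero. Hence both truncations vanish. \qed

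\subsection{Proof of theorem \ref{C}(ii)}
Fix a motivic structure on $\sigma$. The semisimplification of $\sigma$ is then algebraic, so $A\in\A^{\alg}$. By (3.1.1) and (2.1.2),
\[T_V\Phi A=\Phi(A\boxtimes r\bV)=\Phi A\boxtimes V_\sigma.\]
Thus lemma \ref{local} applies to $A\otimes W$ and to $\Phi A\otimes W$, so $A$ is stably closed. The system attached to $wA=i_*\C$ is $r\bH_\sigma$. By proposition \ref{lift}, the motive
\[M=\bs\bH_\sigma\]
satisfies $rM=A$. By (M1), $M$ is perverse and has finite length on each chart.

It remains to lift the isomorphisms $\alpha_V$. We first do this at one point. Let $V\in\Rep((G^\vee)^I)$, and let the subscript $x$ denote restriction to $(x,\dots,x)\in X^I$. The composition rule for Hecke functors gives
\[\bw(T_{V,x}M)_J(V')=\bH_{\sigma,I\sqcup J}(V\boxtimes V')\big|_{\{x\}\times X^J}=\bV'\otimes\bV_x.\]
This is an isomorphism $\bw(T_{V,x}M)\simeq\bw(M\otimes\bV_x)$, and its realization is $w(\alpha_{V,x})$. The motive $M\otimes\bV_x$ is closed, because $\bV_x$ is dualizable. By proposition \ref{temp}, our isomorphism comes from a morphism $T_{V,x}M\to M\otimes\bV_x$. Since $A$ is closed, the realization of this morphism is $\alpha_{V,x}$.

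Now we let the point vary. By adjunction, $\alpha_V$ corresponds to a morphism
\[T_VM\to(M\boxtimes\bV)\otimes\Lambda.\]
The map $\alpha_V$ lifts to motives if and only if this morphism factors through $M\boxtimes\bV$. Equivalently, the induced morphism
\[\beta:T_VM\to(M\boxtimes\bV)\otimes\overline\Lambda\]
must vanish. The formation of $\beta$ commutes with restriction to $x$, by lemma \ref{sharp}(i). So $\beta_x=0$ by the previous paragraph. The source and the target of $r\beta$ are external products of ind-perverse sheaves on $\Bun$ with local systems on the connected variety $X^I$. Restriction to $x$ is faithful on such objects. Hence $r\beta=0$, and so $\beta=0$. \qed

\subsection{Proof of theorem \ref{C}(iii)}
We are in case (H). For each $V$, the algebra $\mathrm{End}(V_\sigma)$ carries a mixed Hodge structure, that is, an action of $\GG$. Its invariants are the endomorphisms of $\bV$. These actions respect composition and tensor products. Hence $\GG$ permutes the tensor automorphisms of the functor $V\mapsto V_\sigma$.

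These automorphisms form the finite set $S_\sigma$, and $\GG$ is connected by (M2). So each of them is fixed by $\GG$, and is an automorphism of $\bH_\sigma$. Therefore $S_\sigma$ acts on the mixed Hodge module $M=\bs\bH_\sigma$. The summand $(M\otimes\chi)^{S_\sigma}$ has realization $A_\chi$. \qed

\section{Appendix A: Automorphic sheaves}
We fix a square root of the canonical bundle of $X$. This removes the half-twist that appears in \cite{GLC}.

\medskip\noindent{\bf (G1)} \cite{NY}, \cite[\S14]{AGKRRV}. An object $F\in\Sh(\Bun)$ lies in $\A$ if and only if $T_VF\in\Sh(\Bun)\otimes\Lisse(X)$ for all $V\in\Rep(G^\vee)$. In that case $T_VF\in\A\otimes\Lisse(X)$.

\medskip\noindent{\bf (G2)} \cite{NY}, \cite[\S\S4, 14, 18]{AGKRRV}. Let $\A^{\all}$ be the category of all complexes of sheaves on $\Bun$, in the analytic topology, with nilpotent singular support. Its stalk functors are corepresented by compact objects. The category $\QCoh(\LS)$ acts on $\A^{\all}$, and $T_V$ is the action of $\E_V$.

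Closed points of $\mathrm{Spec}\,\OO(\LS)$ are the semisimple local systems. The natural functor $\A\to\A^{\all}$ is fully faithful. Its image is $\bigoplus_\sigma\A_\sigma$, where $\A_\sigma$ consists of the objects supported over the point $\sigma$. The action on $\A_\sigma$ factors through the formal completion $\LS_\sigma$ of $\LS$ along the fiber over $\sigma$. This completion is connected, and over it $\E_V$ is an object of $\QCoh(\LS_\sigma)\otimes\Lisse(X)$.

\medskip\noindent{\bf (G3)} \cite[\S16]{AGKRRV}. The category $\A$ is compactly generated, and its compact objects are compact in $\Sh(\Bun)$.

\medskip\noindent{\bf (G4)} \cite{GLC}. There is a $\QCoh(\LS)$-linear equivalence
\[\LL:\A^{\all}\to\IndCoh_{\Nilp}(\LS).\]
This is the precise form of (0.1). Compact objects of the target are the coherent complexes with nilpotent singular support. For $F\in\A$ one has $R\Gamma(\LS,\Psi\LL F)=c(F)$, where $\Psi$ is as in (G7) and $c$ is the Whittaker functional.

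To describe $c$, present the stack of $\omega_X$-twisted bundles for a maximal unipotent subgroup as the quotient of an affine space $\mathbb A^n$ by a unipotent group. Let $p:\mathbb A^n\to\Bun$ be the natural map, and let $\psi:\mathbb A^n\to\mathbb A^1$ be the Whittaker character. The complex $\psi_*p^!F$ is monodromic, and $c(F)$ is its space of vanishing cycles at the origin, cf.\ \cite{NT}. Thus, up to a fixed shift,
\[c(F)=\RHom(u_*\C,\psi_*p^!F),\qquad u:\mathbb A^1\setminus\{1\}\hookrightarrow\mathbb A^1.\]

\medskip\noindent{\bf (G5)} \cite{FR}. With the appropriate shift, all the functors $c\circ T_{V,x}$ are $t$-exact on $\A$. Since $\LS$ is the quotient of an affine scheme by $G^\vee$, this says that $w=\Psi\circ\LL$ is $t$-exact on $\A$.

\medskip\noindent{\bf (G6)} \cite{LZ,GKRV}, \cite[\S\S4, 8]{AGKRRV}. Formula (0.2) is an equivalence between quasi-coherent sheaves on $\LS$ and systems. A sheaf is supported over closed points of $\mathrm{Spec}\,\OO(\LS)$ if and only if each $H_I(V)$ is a union of local systems of finite rank.

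\medskip\noindent{\bf (G7)} \cite{AG,GLC}. For $g>1$ and semisimple $G$, the derived stack of local systems is a classical local complete intersection, so it coincides with $\LS$. In particular, $\QCoh(\LS)$ is the derived category of its heart. The natural functor
\[\Psi:\IndCoh_{\Nilp}(\LS)\to\QCoh(\LS)\]
has a fully faithful left adjoint $\Xi$. Both functors are $\QCoh(\LS)$-linear, and they are equivalences over the smooth locus. Bounded below objects are right orthogonal to the kernel of $\Psi$.

\section{Appendix B: Hodge modules and Nori motives}
The following properties are proved in \cite{Sa} in case (H), and in \cite{IM,Te} in case (N). Their $\infty$-categorical form and the extension to stacks are in \cite{Tu,Tu2}. They are preserved by extending scalars and by adjoining a square root of the Tate twist. We use no other properties of the two theories.

\medskip\noindent{\bf (M1)} The categories $\Mot(S)$ have the six operations and Verdier duality. These preserve compact objects and commute with $r$. The functor $r$ is $t$-exact and is faithful on perverse motives. In particular, it is conservative on bounded below objects.

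\medskip\noindent{\bf (M2)} Perverse motives of finite length over a point form a neutral Tannakian category, with fiber functor $r$. We denote its group by $\GG$. In case (H) this group is connected. Indeed, Mumford--Tate groups are connected, and the double cover that we take stays connected because the Tate character, of type $(-1,-1)$, is not a square.

\medskip\noindent{\bf (M3)} A perverse motive of finite length has a finite weight filtration. The realizations of its graded pieces are semisimple perverse sheaves.

\end{document}
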